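\documentclass[12pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\madm}{m_{\mathrm{ADM}}}
\newcommand{\miso}{m_{\mathrm{iso}}}
\DeclareMathOperator{\Cap}{cap}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Lower semicontinuity of the ADM mass]{Lower semicontinuity of the ADM mass in all dimensions under weak convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total mass is lower semicontinuous, in every dimension $n\geq3$, along sequences of asymptotically flat manifolds with nonnegative scalar curvature and no horizons. The convergence may be pointed $C^0$ convergence or pointed intrinsic flat volume convergence, and the limit need only be asymptotically flat in the $C^0$ sense. Above dimension three, earlier results required $C^2$ convergence, $n\leq7$, and an asymptotically Schwarzschild limit. The main step is a sharp comparison of the isoperimetric profile with that of Schwarzschild space, which we derive from the positive mass theorem by symmetrization. We also show, for $n\geq4$, that semicontinuity fails for intrinsic flat convergence if the volumes are not required to converge.
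\end{abstract}

\maketitle

\section{Introduction}

A minimizing sequence for Bartnik's quasi-local mass can at best be expected to converge locally, so one would like to know what the ADM mass does in a local limit. Jauregui showed that, under natural hypotheses, it can only drop:

\begin{thm}[\cite{J,J2}]\label{thm_old}
Let $3\leq n\leq7$, and let $(M_i,g_i,p_i)$ be asymptotically flat $n$-manifolds without boundary that have nonnegative scalar curvature and no compact minimal hypersurfaces. Suppose they converge in the pointed $C^2$ Cheeger--Gromov sense to an asymptotically flat manifold $(N,h,q)$, which is asymptotically Schwarzschild if $n>3$. Then
\begin{equation}\label{eqn_LSC}
\madm(N,h)\leq\liminf_{i\to\infty}\madm(M_i,g_i).
\end{equation}
\end{thm}

In dimension three, Jauregui and Lee weakened the convergence to $C^0$ \cite{JL}, and then to intrinsic flat volume convergence, assuming a uniform lower bound on the isoperimetric constants \cite{JL2}. They measure the mass of the rough limit by Huisken's isoperimetric mass $\miso$ \cite{Hu}. The preservation of scalar curvature bounds under intrinsic flat volume convergence was also recently proved in dimension three \cite{VF}.

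It was conjectured in \cite{J2} that neither $n\leq7$ nor the Schwarzschild asymptotics is needed in Theorem \ref{thm_old}. Weaker convergence for $n>3$ was also left open there. The Riemannian Penrose inequality of Bi and Zhu \cite{BZ} bears on the restriction $n\leq7$. However, \cite{J2} uses that inequality through an estimate of McCormick and Miao \cite{MM} involving the curvature of a hypersurface, which is lost in a weak limit. The proofs in \cite{JL,JL2} rest instead on inverse mean curvature flow \cite{HI} and are confined to $n=3$. Our main result removes all of these restrictions. The definitions are in Section \ref{sec_background}.

\begin{thm}\label{thm_main}
Let $n\geq3$, and let $(M_i,g_i,p_i)$ be asymptotically flat $n$-manifolds with nonnegative scalar curvature, empty or minimal boundary, and no horizons. Suppose that either
\begin{enumerate}
\item[(i)] they converge in the pointed $C^0$ Cheeger--Gromov sense to a $C^0$ asymptotically flat manifold $N$, or
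\item[(ii)] they are oriented and converge in the pointed intrinsic flat volume sense to an asymptotically flat local integral current space $N$.
\end{enumerate}
Then
$$\miso(N)\leq\liminf_{i\to\infty}\madm(M_i,g_i).$$
If the end of $N$ is asymptotically flat in the usual smooth sense, then \eqref{eqn_LSC} holds.
\end{thm}

A horizon contains a compact minimal hypersurface in the interior, smooth if $n\leq7$ and smooth off a set of dimension at most $n-8$ in general. So Theorem \ref{thm_main} contains Theorem \ref{thm_old}. For $n=3$ it removes the isoperimetric hypothesis of \cite{JL2}.

The key is the following comparison. Let $\cV(A)$ be the supremum of the volumes of regions that enclose $\partial M$ and have perimeter at most $A$, or $-\infty$ if there are none. In the Schwarzschild space of mass $m$, let $A_m$ be the area of the horizon, and let $V_m(A)$ be the volume between the horizon and the symmetric sphere of area $A$.

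\begin{thm}\label{thm_profile}
Let $(M,g)$ be an asymptotically flat manifold of dimension $n\geq3$ with nonnegative scalar curvature, empty or minimal boundary, and ADM mass $m$. Then $\cV-V_m$ is finite and nonincreasing on $(A_m,\infty)$.
\end{thm}

The function is identically zero for Schwarzschild space. Its finiteness says that the least area needed to enclose $\partial M$ is at most $A_m$. This is the Riemannian Penrose inequality \cite{HI,B,BL,BZ}, which we do not use and therefore prove anew. Together with Lemma \ref{lemma_spheres}, the theorem also gives $\miso=\madm$. See \cite{JL,CESY} for this equality when $n=3$, and \cite{EM,Iso} for large isoperimetric regions in a fixed manifold of higher dimension. What matters for semicontinuity is that Theorem \ref{thm_profile} has no error term depending on $M$.

\begin{remark}
We use the positive mass theorem for smooth manifolds, through Theorem \ref{thm_MC} below. It is classical for $n\leq7$; see \cite{Lee}. For general $n$ we rely on \cite{SY22,BW}.
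\end{remark}

Finally, it was conjectured in \cite{J} that semicontinuity holds for pointed intrinsic flat convergence alone. For $n\geq4$ this is false, so the volume hypothesis in (ii) cannot be dropped. We do not settle this question for $n=3$.

\begin{thm}\label{thm_example}
For each $n\geq4$ there are asymptotically flat metrics $g_i$ and $h$ on $\R^n$, with positive scalar curvature and no compact minimal hypersurfaces, such that $(\R^n,g_i,0)\to(\R^n,h,0)$ in the pointed intrinsic flat sense and $\lim_i\madm(g_i)<\madm(h)$.
\end{thm}

\section{Motivation and examples}\label{sec_examples}

Throughout, $\omega$ is the area of the unit $(n-1)$-sphere, $c_n=\frac{n-2}{2(n-1)}$, and $r(A)=(A/\omega)^{1/(n-1)}$. Mean curvature is taken with respect to the normal pointing toward infinity, and is positive for Euclidean spheres.

\subsection{The Schwarzschild profile}
For $\mu\geq0$ we have $A_\mu=\omega(2\mu)^{\frac{n-1}{n-2}}$, $V_\mu(A_\mu)=0$, and
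\begin{equation}\label{eqn_Vprime}
V_\mu'(A)=\frac{r}{n-1}\left(1-2\mu r^{2-n}\right)^{-1/2},\qquad r=r(A).
\end{equation}
This is the reciprocal of the mean curvature of the sphere of area $A$, and it increases with $\mu$. For any constant $C$,
\begin{equation}\label{eqn_expansion}
V_\mu(A+C)=V_0(A)+\tfrac12\omega\mu\, r(A)^2+o\left(r(A)^2\right)\qquad\text{as }A\to\infty.
\end{equation}

\subsection{Two harmonic functions}\label{sec_model}
Fix $\mu>0$ and $A>A_\mu$. Write the Schwarzschild metric as $(1+\frac{\mu}{2y})^{4/(n-2)}\delta$ with $y=|x|^{n-2}$. The sphere of area $A$ is $\{y=y_0\}$ for some $y_0>\mu/2$, and its mean curvature is $H_0=1/V_\mu'(A)$. We label the larger spheres by the additional volume $v\geq0$ they enclose. Their areas are
$$J(v)=V_\mu^{-1}(V_\mu(A)+v),$$
an increasing Lipschitz function. The harmonic function $(y-y_0)/(y+\mu/2)$ gives the capacity of $\{y=y_0\}$:
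\begin{equation}\label{eqn_modelcap}
\Big((n-2)\omega\int_0^\infty J^{-2}\,dv\Big)^{-1}=y_0+\frac\mu2.
\end{equation}

For $b\geq y_0$, the function $u_b=(y+b)/(y+\mu/2)$ is also harmonic. We regard
$$\phi_b=\frac{|\nabla u_b|}{u_b}=\frac{(n-2)(b-\mu/2)\,|x|^{n-1}}{(y+b)(y+\mu/2)^{n/(n-2)}}$$
as a function of $v$. Since $\operatorname{div}(-\nabla u_b/u_b)=\phi_b^2$,
\begin{equation}\label{eqn_riccati}
(\phi_bJ)'=\phi_b^2,\qquad\lim_{v\to\infty}\phi_bJ=(n-2)\omega(b-\mu/2).
\end{equation}
Multiplying the metric by $u_{y_0}^{4/(n-2)}$ makes $\{y=y_0\}$ minimal, so $\phi_{y_0}(0)=c_nH_0$. Moreover, $\phi_b(0)$ increases strictly with $b$, and
$$\frac{d\log\phi_b}{d\log|x|}=n-1-\frac{(n-2)y}{y+b}-\frac{ny}{y+\mu/2}$$
decreases in $y$ and is negative at $y=b=y_0$. Hence, for $b>y_0$ close to $y_0$,
\begin{equation}\label{eqn_phi}
c_nH_0<\phi_b(0)\quad\text{and}\quad\phi_b(v)\leq\phi_b(0)\ \text{ for all }v\geq0.
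\end{equation}

\subsection{The idea of the proof}
Observe that $\mu=(y_0+\mu/2)-(y_0-\mu/2)$ is the capacity of the sphere minus the leading coefficient of $u_{y_0}$. In any manifold of nonnegative scalar curvature, the analogous difference bounds the mass from below. Suppose a region maximizes Huisken's quantity $|\Omega|-V_\mu(P(\Omega))$. Its boundary then has the area and mean curvature of a Schwarzschild sphere, and its exterior satisfies the Schwarzschild isoperimetric inequality. Symmetrization compares both terms with the model and gives $m\geq\mu$. For $\mu>m$ there is therefore no such maximizer, and this forces monotonicity.

The use of isoperimetric profiles for the Penrose inequality goes back to Bray's thesis \cite{B0}. Schwartz \cite{Sc} used symmetrization of capacity for it in the conformally flat case. We treat the second term by adapting the level set method of Bossel \cite{Bo} and Daners \cite{Da} for Robin eigenvalues.

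\section{Background}\label{sec_background}

A complete, connected, smooth Riemannian $n$-manifold $(M,g)$, possibly with compact boundary, is \textbf{asymptotically flat (AF)} if its scalar curvature is integrable and the complement of a compact set has coordinates $\{|x|>\rho_0\}$ in which $\partial^\gamma(g_{jk}-\delta_{jk})=O(|x|^{-\tau-|\gamma|})$ for $|\gamma|\leq2$, where $\tau>\frac{n-2}2$. Its mass is
$$\madm=\frac1{2(n-1)\omega}\lim_{r\to\infty}\int_{|x|=r}(\partial_jg_{jk}-\partial_kg_{jj})\frac{x^k}r.$$
The \textbf{capacity} $\Cap(\Sigma)$ of a compact set is the infimum of $\frac1{(n-2)\omega}\int|\nabla\psi|^2$ over compactly supported smooth $\psi$ equal to $1$ on $\Sigma$. We use two known inequalities. The first follows from the positive mass theorem by Bray's doubling argument.

\begin{thm}[\cite{B,BL,BZ}]\label{thm_MC}
An AF manifold of dimension $n\geq3$ with nonnegative scalar curvature and smooth minimal boundary $\Sigma$ has $\madm\geq\Cap(\Sigma)$. If the boundary is empty, $\madm\geq0$.
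\end{thm}

\begin{thm}[\cite{B0,BM}]\label{thm_BM}
In the exterior Schwarzschild space of mass $m>0$ and dimension $n\geq3$, a hypersurface of area $A$ enclosing the horizon bounds volume at most $V_m(A)$.
\end{thm}

To handle the boundary, attach a compact manifold $M_0$ along $\partial M$ and extend $g$ smoothly, obtaining $\hat M$. A \textbf{region} is a set $F\supset M_0$ of finite volume and finite perimeter $P(F)$ in $\hat M$. We write $|F|$ for the volume of $F\cap M$. Asymptotic flatness gives a constant $c>0$ with
\begin{equation}\label{eqn_isop}
P(G)\geq c\operatorname{vol}(G)^{\frac{n-1}n}\qquad\text{for all }G\subset\hat M\text{ of finite volume}.
\end{equation}

A region $F$ is \textbf{almost-minimizing} if there are $\Lambda$ and $r_0>0$ such that $P(F)\leq P(F')+\Lambda\operatorname{vol}(F\triangle F')$ whenever $F\triangle F'$ lies in a ball of radius $r_0$. If $F$ contains a smooth compact domain, it suffices to check this for competitors containing that domain. By standard regularity theory \cite{Ma}, such an $F$ may be taken compact, and $\partial F$ is a $C^1$ hypersurface off a closed singular set of dimension at most $n-8$. Any point of $\partial F$ touched by a ball, from either side, is regular.

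\begin{definition}
A \textbf{horizon} is the boundary of a region $F$ with $|F|>0$ that minimizes perimeter among all regions sufficiently close to it in $L^1$.
\end{definition}

If $\partial M$ is empty or minimal, the strong maximum principle shows that a horizon consists of a nonempty compact minimal hypersurface in the interior, possibly together with components of $\partial M$.

Our limit spaces are modeled on those of \cite{JL,JL2}.

\begin{definition}
Let $N$ be a $C^0$ Riemannian $n$-manifold or a complete $n$-dimensional local integral current space. We call $N$ \textbf{($C^0$) asymptotically flat} if the complement of a compact set $K$ is identified with $\{|x|>\rho_0\}$, equipped with a continuous Riemannian metric $h$ tending to $\delta$ at infinity. On this end, the distance of $N$ must agree locally with that of $h$, and the current must be given by integration. The sets $N_\rho=K\cup\{|x|\leq\rho\}$ must be compact, and each bounded set must lie in one of them.
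\end{definition}

Fix $\rho_1>\rho_0$ with $\frac12\delta\leq h\leq2\delta$ for $|x|\geq\rho_1$. A \emph{large domain} is a compact set $\Omega\supset N_{2\rho_1}$ bounded by a smooth hypersurface in the end, whose area we denote by $P(\Omega)$. The \textbf{isoperimetric mass} is
$$\miso(N)=\sup_{\{\Omega_j\}}\limsup_{j\to\infty}\frac{2\left(|\Omega_j|-V_0(P(\Omega_j))\right)}{\omega\,r(P(\Omega_j))^2},$$
where $\{\Omega_j\}$ ranges over exhaustions by large domains.

\textbf{Pointed $C^0$ Cheeger--Gromov convergence} to $(N,h,q)$ provides, for each $r$, an open set $U\supset B(q,r)$ and embeddings $\Phi_i:U\to M_i$, with images containing $B(p_i,r)$, such that $\Phi_i^*g_i\to h$ uniformly.

\textbf{Pointed intrinsic flat convergence} \cite{SW,JL2} provides, for arbitrarily large $r$, isometric embeddings of the balls $B(p_i,r)$ and $B(q,r)$ into a complete separable metric space $Z$, in which $p_i\to q$ and the currents $T_i$ of the balls converge in the flat sense to the current $T$ of $B(q,r)$. It is \textbf{volume convergence} if also $\mathbf M(T_i)\to\mathbf M(T)$. On a Riemannian piece the mass measure is the Riemannian volume \cite{JL2}.

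\section{The isoperimetric profile of asymptotically flat metrics}

In this section we prove Theorem \ref{thm_profile}. We first extend Theorem \ref{thm_MC} to non-minimal boundaries by a conformal change, in the spirit of Hirsch and Miao \cite{HM}.

\begin{lemma}\label{lemma_robin}
Let $(X,g)$ be AF with nonnegative scalar curvature, and Schwarzschild outside a compact set. Suppose that the mean curvature of $\partial X$ satisfies $c_nH\leq\beta_1\chi$, where $\beta_1>0$ and $\chi\geq0$ is a smooth function. Suppose also that, for some constants $\beta_2>\beta_1$ and $e$,
\begin{equation}\label{eqn_robin}
\int_X|\nabla u|^2-\beta_2\int_{\partial X}\chi u^2\geq-(n-2)\omega e
\end{equation}
whenever $u-1$ has compact support. Then $\madm\geq\Cap(\partial X)-e$.
\end{lemma}

\begin{proof}
Taking $u=1+tw$ with $t\to\infty$ shows that $\int|\nabla w|^2\geq\beta_2\int\chi w^2$ for compactly supported $w$. Hence
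$$\cE(u)=\int_X|\nabla u|^2-c_n\int_{\partial X}Hu^2$$
is strictly convex and coercive on $1+\dot W^{1,2}(X)$. Its minimizer $u$ is harmonic and satisfies $\partial_\nu u=-c_nHu$. It is positive, by $\cE(|u|)=\cE(u)$ and the maximum principle. Write $u=1+a|x|^{2-n}+O(|x|^{1-n})$. Integration by parts gives $\cE(u)=-(n-2)\omega a$, so $a\leq e$.

The metric $u^{4/(n-2)}g$ has nonnegative scalar curvature, minimal boundary, and mass $\madm+2a$. Let $\psi=1-\Cap(\partial X)|x|^{2-n}+\cdots$ be $g$-harmonic and vanish on $\partial X$. Then $\psi/u$ is harmonic for the new metric, so the new capacity is $\Cap(\partial X)+a$. Now apply Theorem \ref{thm_MC}.
\end{proof}

\begin{prop}\label{prop_key}
Let $(M,g)$ be as in Theorem \ref{thm_profile}, and Schwarzschild outside a compact set. Let $\mu>0$, and let $\Omega$ be an almost-minimizing region with $A=P(\Omega)>A_\mu$. With $H_0$ and $J$ as in Section \ref{sec_model}, suppose that
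\begin{enumerate}
\item[(1)] the regular part of $\partial\Omega\setminus\partial M$ is smooth with mean curvature $H_0$, and
\item[(2)] $P(F)\geq J(|F\setminus\Omega|)$ for every region $F\supset\Omega$.
\end{enumerate}
Then $m\geq\mu$.
\end{prop}

If $\partial\Omega$ is smooth, one can simply take $E=\Omega$ below. The auxiliary domains serve to handle singularities.

\begin{proof}
Fix $b>y_0$ satisfying \eqref{eqn_phi}, and put $\phi=\phi_b$, $\beta=\phi(0)$, and $e=b-\mu/2$. Choose $\kappa>1$ and a small $\epsilon\in(0,1)$ such that
$$\beta_1:=c_n(H_0+2\epsilon)<\beta/\kappa^3.$$
Let $\theta\in(0,1)$ be a small number, to be fixed in Step 2.

\emph{Step 1: a region that is regular wherever its mean curvature is positive.}
Cover the singular set of $\partial\Omega$ by finitely many balls of small total boundary area, and push the rest of $\partial\Omega$ slightly outward. This gives a region $\Omega^+$ containing a neighborhood of $\Omega$, with $P(\Omega^+)+|\Omega^+\setminus\Omega|\leq A+\theta$.

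A point of $\partial\Omega$ touched by an exterior ball either lies on $\partial M$, where $M_0$ is an inner barrier, or is a regular point with mean curvature $H_0$. So Lemma \ref{lemma_smooth} in the Appendix gives a smooth domain $D$ with $\Omega\subset D\subset\Omega^+$ and mean curvature at most $H_0+\epsilon$.

Let $E$ minimize $P(F)+\epsilon|F|$ among regions $F\supset D$. It is almost-minimizing, and comparison with $\Omega^+$ gives $P(E)\leq A+\theta$. The contact set $\Gamma=\partial E\cap\partial D$ consists of regular points. Off $\Gamma$, the regular part of $\partial E$ is smooth with mean curvature $-\epsilon$. Fix a smooth function $\chi:\hat M\to[0,1]$ equal to $1$ on $\Gamma$, whose compact support avoids the singular set of $\partial E$.

Let $X=\hat M\setminus E$. A bounded component $G$ of $X$ would satisfy $P(G)\leq\min\{\epsilon|G|,A+1\}$, which contradicts \eqref{eqn_isop} for small $\epsilon$. So $X$ is connected.

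\emph{Step 2: a relative isoperimetric inequality.}
Let $G\subset X$ have finite volume $v$ and finite perimeter. Let $p$ be its perimeter in $X$, and let $S$ be the area of the part of its reduced boundary lying on $\partial E$. Then $P(G)=p+S$ and $P(E\cup G)=P(E)+p-S$. The minimality of $E$, hypothesis (2), and \eqref{eqn_isop} give, respectively,
$$p\geq S-\epsilon v,\qquad p\geq S+J(v)-A-\theta,\qquad p+S\geq cv^{\frac{n-1}n}.$$
The first and third imply $2p\geq cv^{(n-1)/n}-v$. Since $J$ is Lipschitz and $J(0)=A$, there is $v_1>0$, independent of $\theta$, such that $(\kappa-1)p\geq v+J(v)-A$ when $v\leq v_1$. When $v\geq v_1$, the second inequality gives $(\kappa-1)p\geq\theta$, provided $\theta$ is small. Adding these to the first and second inequalities, respectively, we get in both cases
$$\kappa p\geq S+J(v)-A.$$
We also take $\theta\leq(\kappa-1)A$, so that $S\leq P(E)\leq\kappa A$. By \eqref{eqn_phi} and \eqref{eqn_riccati},
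\begin{align}
\phi(v)\kappa p-\beta\frac S\kappa&\geq\phi(v)(J(v)-A)-(\beta-\phi(v))\frac S\kappa\nonumber\\
&\geq\phi(v)J(v)-\beta A=\int_0^v\phi^2.\label{eqn_sets}
\end{align}

\emph{Step 3: symmetrization.}
Let $w\in W^{1,2}_{\mathrm{loc}}(X)$ have finite Dirichlet energy, and suppose $w-w_\infty\in L^{2n/(n-2)}$ near infinity for a constant $w_\infty\geq0$. We claim that
\begin{equation}\label{eqn_homog}
\int_X|\nabla w|^2+(n-2)\omega e\,w_\infty^2\geq\frac\beta{\kappa^3}\int_{\partial E}\chi w^2.
\end{equation}
It suffices to treat $w_\infty=1$. The case $w_\infty>0$ follows by scaling, and the case $w_\infty=0$ by considering $1+tw$ as $t\to\infty$. By truncation and approximation, we may assume that $w\geq1$ is bounded, locally Lipschitz, and equal to $1$ near infinity.

Let $v(t),p(t),S(t)$ be the quantities of Step 2 for $G=\{w>t\}$. They are defined for almost every $t>1$. Put $\Phi=\phi(v(w))$ on $\{w>1,\nabla w\neq0\}$, and $\Phi=0$ elsewhere. The coarea formula gives $\int_{\{w>t\}}\Phi^2\leq\int_0^{v(t)}\phi^2$. Hence
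\begin{align*}
\int_X\Phi^2w^2&\leq\int_0^\infty\phi^2+\int_1^\infty2t\Big(\int_0^{v(t)}\phi^2\Big)dt,\\
\int_X2\Phi w|\nabla w|&=\int_1^\infty2t\,\phi(v(t))\,p(t)\,dt,\\
\int_{\partial E}\chi w^2&\leq\kappa A+\int_1^\infty2t\,S(t)\,dt.
\end{align*}
Now integrate $\kappa^2|\nabla w|^2\geq2\kappa\Phi w|\nabla w|-\Phi^2w^2$, and use \eqref{eqn_sets} and \eqref{eqn_riccati}:
$$\kappa^2\int_X|\nabla w|^2-\frac\beta\kappa\int_{\partial E}\chi w^2\geq-\beta A-\int_0^\infty\phi^2=-(n-2)\omega e.$$
Dividing by $\kappa^2>1$ proves \eqref{eqn_homog}.

\emph{Step 4: passing to a smooth boundary.}
Apply Lemma \ref{lemma_smooth} to $E$ with $\eta=(H_0+2\epsilon)\chi-\epsilon$, using $D$ as the inner barrier along $\Gamma$. Let $X_j$ be the closure of the unbounded component of $\hat M\setminus D_j$. For large $j$, its boundary satisfies $c_nH\leq\beta_1\chi$. Every compact subset of the connected set $X$ eventually lies in $X_j$. Near $\supp\chi$, the boundaries $\partial X_j$ are graphs converging in $C^1$ to $\partial E$.

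Fix $\beta_2\in(\beta_1,\beta/\kappa^3)$. We claim that \eqref{eqn_robin} holds on $X_j$ for large $j$. Otherwise, after normalizing, there are functions $w_j$ on a subsequence of the $X_j$, equal to constants $a_j>0$ near infinity, with
$$\int_{\partial X_j}\chi w_j^2=1,\qquad\int_{X_j}|\nabla w_j|^2+(n-2)\omega e\,a_j^2<\beta_2.$$
By the Sobolev inequality at infinity and the Poincar\'e inequality, a subsequence converges weakly in $W^{1,2}_{\mathrm{loc}}(X)$ to some $w$ with $w_\infty=\lim a_j$. The $w_j$ are also bounded in $W^{1,2}$ up to the boundary near $\supp\chi$. Flattening the graphs and using the compactness of the trace gives $\int_{\partial E}\chi w^2=1$. This contradicts \eqref{eqn_homog}. Lemma \ref{lemma_robin} therefore gives $m\geq\Cap(\partial X_j)-e$.

It remains to estimate the capacity, as P\'olya and Szeg\H{o} do \cite{PS}. Let $\psi$ be a test function, extended by $1$ inside $\partial X_j$, and let $v(t)=|\{\psi>t\}\setminus\Omega|$. By the coarea formula, hypothesis (2), and the Cauchy--Schwarz inequality,
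$$\int|\nabla\psi|^2\geq\int_0^1\frac{J(v(t))^2}{|v'(t)|}\,dt\geq\Big(\int_0^\infty J^{-2}\,dv\Big)^{-1}.$$
So $\Cap(\partial X_j)\geq y_0+\mu/2$ by \eqref{eqn_modelcap}, and $m\geq\mu-(b-y_0)$. Let $b\searrow y_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_profile}]
We first reduce to Schwarzschild ends. The density theorem of Schoen and Yau (see \cite{B,Lee}) approximates $g$ by metrics of nonnegative scalar curvature that equal $U^{4/(n-2)}\delta$ near infinity, with $U$ harmonic. The metrics converge uniformly and the masses converge. A Neumann condition on the conformal factor keeps $\partial M$ minimal.

Following \cite{B0}, take $m'$ slightly larger than the new mass. Take a large coordinate sphere, and then $\epsilon'>0$ so small that $U'=1-\epsilon'+\frac{m'}2|x|^{2-n}$ exceeds $U$ on it. Outside this sphere, replace $U$ by a mollification of the superharmonic function $\min\{U,U'\}$. The resulting metric is exactly Schwarzschild near infinity, with mass $(1-\epsilon')m'>0$.

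If $\lambda^{-2}g\leq\tilde g\leq\lambda^2g$, then $\cV_g(A)\leq\lambda^n\cV_{\tilde g}(\lambda^{n-1}A)$, and likewise with the metrics exchanged. Also, $V_\mu$ is continuous in $\mu$. It is therefore enough to assume that $g$ is Schwarzschild of mass $m>0$ near infinity, and to prove that
\begin{equation}\label{eqn_mono}
\cV(A_2)-V_\mu(A_2)\leq\cV(A_1)-V_\mu(A_1)\qquad\text{for }\mu>m,\ A_\mu<A_1<A_2.
\end{equation}
Finiteness then follows, since $\cV<\infty$ by \eqref{eqn_isop} and $\cV(A_2)>-\infty$ for large $A_2$.

Suppose \eqref{eqn_mono} fails. Then the functional
$$\cF(F)=|F|-V_\mu(\max\{P(F),A_1\})$$
on regions satisfies
\begin{equation}\label{eqn_sup}
\sup\cF>\cV(A_1)-V_\mu(A_1).
\end{equation}
Adding a fixed large coordinate ball to $F$ and applying Theorem \ref{thm_BM} gives $|F|\leq V_m(P(F)+C)+C$. Since $\mu>m$, \eqref{eqn_expansion} shows that $\cF(F)\to-\infty$ as $P(F)\to\infty$. Thus a maximizing sequence $F_j$ has bounded perimeter and volume, and $P(F_j)>A_1$ for large $j$ by \eqref{eqn_sup}. A subsequence converges in $L^1_{\mathrm{loc}}$ to a region $\Omega$.

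Cut $F_j$ along a coordinate sphere whose radius tends slowly to infinity, chosen so that the area of the cut tends to zero. The inner parts converge to $\Omega$ in $L^1$. Along a subsequence, the perimeters of the inner and outer parts tend to $a'\geq P(\Omega)$ and $a''$, with $a'+a''\geq A_1$. The Euclidean isoperimetric inequality, applied to the outer parts, gives
$$\sup\cF\leq|\Omega|+V_0(a'')-V_\mu(a'+a'').$$
By \eqref{eqn_Vprime}, the right side is decreasing in $a''$ as long as $a'+a''\geq A_1$. If $a'<A_1$, it is thus at most $|\Omega|+V_0(A_1-a')-V_\mu(A_1)$. Adding distant balls to the inner parts shows that this is at most $\cV(A_1)-V_\mu(A_1)$, contrary to \eqref{eqn_sup}. Hence $a'\geq A_1$, and
$$\sup\cF\leq|\Omega|-V_\mu(a')\leq\cF(\Omega).$$

So $\Omega$ is a maximizer, and $A=P(\Omega)>A_1$ by \eqref{eqn_sup}. Since $V_\mu'$ has a positive lower bound, $\Omega$ is almost-minimizing. The first variation of $\cF$ gives hypothesis (1) of Proposition \ref{prop_key}. The inequality $\cF(F)\leq\cF(\Omega)$ for $F\supset\Omega$ gives hypothesis (2). Thus $m\geq\mu$, a contradiction.
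\end{proof}

\section{Proof of Theorem \ref{thm_main}}

The convergence enters only through the following lemma. Part (b) says that a region of bounded perimeter cannot bisect a large domain.

\begin{lemma}\label{lemma_transfer}
Assume (i) or (ii), and let $A>0$. There is a constant $C=C(N,A)$ such that, for every large domain $\Omega\subset N$, there are bounded sets $\Omega_i\subset M_i$ with the following properties.
\begin{enumerate}
\item[(a)] $|\Omega_i|\to|\Omega|$, and for large $i$ the perimeter of $\Omega_i$ in the interior of $M_i$ is at most $P(\Omega)+C$.
\item[(b)] For large $i$, every region $W$ of $M_i$ with $P(W)\leq A$ satisfies
$$\min\{|\Omega_i\cap W|,|\Omega_i\setminus W|\}\leq C.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\rho$ with $\Omega\subset N_\rho$, and let $Q'=\{\rho_1<|x|<\rho\}$. Since $\rho\geq2\rho_1$, the Euclidean relative isoperimetric inequality holds in $Q'$ with a constant depending only on $n$. Consequently:
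\begin{enumerate}
\item[$(*)$] If a set has Euclidean perimeter at most $C(n)A$ in $Q'$, then either it or its complement meets $N_\rho$ in volume at most $|N_{\rho_1}|+C'(n)A^{n/(n-1)}$.
\end{enumerate}
In case (i), take $\Omega_i=\Phi_i(\Omega)$. Then (a) is clear, and (b) follows by applying $(*)$ to $\Phi_i^{-1}(W)$.

In case (ii), choose $r$ with $N_{\rho+1}\subset B(q,r-1)$ and work in $Z$. Let $\nu_i$ and $\nu$ be the mass measures of $T_i$ and $T$. Mass is lower semicontinuous on open sets and the total masses converge, so $\nu_i\to\nu$ weakly. As in \cite{JL2}, we use sublevel sets of a Lipschitz function. Let $f=\dist_Z(\cdot,\Omega)$. As $t\to0$,
$$\limsup_{i\to\infty}\nu_i\{t\leq f\leq2t\}\leq\nu\{t\leq f\leq2t\}=(P(\Omega)+o(1))\,t.$$
By the coarea formula and a diagonal argument, there are $t_i\to0$ such that the sets $\Omega_i=B(p_i,r)\cap\{f<t_i\}$ satisfy (a) and $\nu_i\llcorner\Omega_i\to\nu\llcorner\Omega$. These sets stay away from $\partial B(p_i,r)$ because $p_i\to q$.

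For (b), consider regions $W_i$ with $P(W_i)\leq A$ along any subsequence, and let $G_i=B(p_i,r)\setminus W_i$. Passing to a further subsequence, $\nu_i\llcorner G_i\to w\nu$ for some function $0\leq w\leq1$. Then $|\Omega_i\setminus W_i|\to\int_\Omega w\,d\nu$. By $(*)$, it suffices to show that on $Q'$ the function $w$ is the indicator of a set of Euclidean perimeter at most $C(n)A$.

Let $Q$ be a closed annulus slightly larger than $Q'$. Let $O\subset Z$ be an open neighborhood of $\overline{Q'}$ with $\overline O\cap\supp\nu\subset Q$. Construct sets $Q_i$ from $Q$ in the same way as $\Omega_i$ from $\Omega$. For each fixed $t>0$, the measure $\nu_i(O\cap\{\dist_Z(\cdot,Q)\geq t\})$ tends to zero. So we can arrange in addition that both $\nu_i(O\setminus Q_i)$ and the perimeter of $Q_i$ in $O\cap\operatorname{int}M_i$ tend to zero.

The integral currents $S_i=T_i\llcorner(G_i\cap Q_i)$ have bounded mass and bounded boundary mass, and $\limsup\|\partial S_i\|(O)\leq A$. Their supports are compact and approach $Q$, so they lie in a single compact set. By the compactness and closure theorems of \cite{AK}, a subsequence converges weakly to an integral $n$-current $S$ supported in $Q$. Since $Q$ is bi-Lipschitz to a Euclidean annulus, $S=T\llcorner\vartheta$ for an integer-valued $BV$ function $\vartheta$.

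Lower semicontinuity of mass, applied to $S_i$ and to $T_i-S_i$, gives $|\vartheta|\leq w$ and $|1-\vartheta|\leq1-w$ almost everywhere on $Q'$. Hence $w=\vartheta\in\{0,1\}$ there. Finally, $\|\partial S\|(O)\leq A$ and the coordinates are locally $2$-bi-Lipschitz on $Q'$, which gives the perimeter bound.
\end{proof}

We now prove Theorem \ref{thm_main}. The masses $m_i=\madm(M_i,g_i)$ are nonnegative, and we may assume $\liminf m_i<\infty$. Fix $\mu>\liminf m_i$ and pass to a subsequence with $m_i<\mu$. Let $C$ be the constant of Lemma \ref{lemma_transfer} for $A=A_\mu$, and let $\Omega$ be a large domain with $|\Omega|>2C$. Take $i$ large enough that (a) and (b) hold and $|\Omega_i|>2C$.

We claim that every region $W$ of $M_i$ with $P(W)\leq A_\mu$ has $|\Omega_i\cap W|\leq C$. If not, then by (b) some such region satisfies
\begin{equation}\label{eqn_half}
|\Omega_i\cap W|\geq\tfrac12|\Omega_i|.
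\end{equation}
Minimize the perimeter among all regions satisfying \eqref{eqn_half}. A minimizer exists by \eqref{eqn_isop} and $L^1_{\mathrm{loc}}$ compactness. Its perimeter is at most $A_\mu$, so (b) shows that it satisfies \eqref{eqn_half} strictly. It therefore minimizes perimeter among all nearby regions, and its boundary is a horizon. This contradiction proves the claim.

Let $\cV_i$ be the profile of $M_i$, and put $A'=A_\mu+P(\Omega)+C$. Using the competitors $W\cup\Omega_i$, the claim and (a) give
$$\cV_i(A')\geq\cV_i(A_\mu)+|\Omega_i|-C.$$
On the other hand, $A_\mu>A_{m_i}$, so Theorem \ref{thm_profile} and \eqref{eqn_Vprime} show that $\cV_i(A_\mu)$ is finite and
$$\cV_i(A')-\cV_i(A_\mu)\leq V_{m_i}(A')-V_{m_i}(A_\mu)\leq V_\mu(A').$$
Letting $i\to\infty$, we obtain
$$|\Omega|\leq V_\mu\left(P(\Omega)+A_\mu+C\right)+C.$$
As $C$ is independent of $\Omega$, \eqref{eqn_expansion} gives $\miso(N)\leq\mu$. Now let $\mu\searrow\liminf m_i$. The last assertion of the theorem follows from Lemma \ref{lemma_spheres}. \qed

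\section{Failure of semicontinuity without volume convergence}

We prove Theorem \ref{thm_example} by inserting thin shortcuts, an idea taken from \cite{LNN,LT,KX}. We place them so that the coordinate spheres remain mean-convex.

Let $g_S$ be the unit metric on $S^{n-1}$. Take smooth metrics
$$g_0=ds^2+\varrho_0(s)^2g_S,\qquad h=ds^2+\varrho(s)^2g_S$$
on $\R^n$, defined by $\varrho'=(1-2\mu(\varrho)\varrho^{2-n})^{1/2}>0$ and the same equation for $\varrho_0$ with $\mu_0$ in place of $\mu$. Here $\mu_0\leq\mu$ are functions with positive derivative on $(0,\infty)$. They equal the same small multiple of $\varrho^n$ on $[0,1]$ and converge rapidly to limits $m_0<m$. The two metrics are AF, with positive scalar curvature and masses $m_0$ and $m$. The function $a=\log(\varrho_0/\varrho)$ is bounded and nonnegative, vanishes for $s\leq1$, and satisfies $a'\leq\varrho_0'/\varrho_0$.

Fix $i$. Let $a_i$ be $a$ times a nonincreasing cutoff that equals $1$ for $s\leq i$ and $0$ for $s\geq i+1$. Let $\chi_i(s)$ be a cutoff equal to $1$ on $[1,i+1]$ and supported in $[\frac12,i+2]$. Since $n\geq4$, we can choose finitely many disjoint great circles in $S^{n-1}$ such that every great circle is within $1/i$ of one of them. Take disjoint tubes of small radius $r_1$ about them, and put $l=n-3$. Define $g_i=ds^2+\varrho_0^2\gamma(s)$, where $\gamma=g_S$ outside the tubes and
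$$\gamma=\frac{dr^2}{1-\chi_i(s)\xi(r)}+\sin^2r\;g_{S^l}+e^{-2a_i(s)\lambda(r)}\cos^2r\;dt^2$$
inside. The functions $\lambda$ and $\xi$ are chosen as follows.

Given a large $K$, take $r_0\ll r_1$ and $\lambda(r)=\int_r^{r_0}\sigma(r')\,dr'/r'$. Here $\sigma\geq0$ is smooth with compact support in $(0,r_0)$, it is normalized so that $\lambda(0)=1$, and $\int|\sigma'|$ is very small. Take $\xi\geq0$ smooth, equal to a multiple of $r^2$ near $0$, and nondecreasing on $[0,r_1/2]$, with
$$\xi'\geq K\left(|\sigma'|+\sigma^2/r+r\right)\quad\text{on }[0,r_0].$$
Then $\xi\geq K\sigma$. On $[r_1/2,r_1]$, cut $\xi$ off to zero. Since $\int\sigma^2/r\leq\sup\sigma\leq\int|\sigma'|$, we can make $\sup\xi$, and $|\xi'|$ on $[r_1/2,r_1]$, as small as we wish after $K$ and $r_1$ are fixed.

Let $R_S=(n-1)(n-2)$. Where $\chi_i=1$, the formula for a doubly warped product gives
\begin{align*}
R_\gamma={}&(1-\xi)\Big(R_S-\frac{2a_i\sigma'}r-\frac{2a_i(l-1)\sigma+2a_i^2\sigma^2}{r^2}+O(\sigma)\Big)\\
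&+\frac{l(l-1)\xi}{\sin^2r}+\xi'\Big(l\cot r-\tan r+\frac{a_i\sigma}r\Big).
\end{align*}
Where $\chi_i<1$ we have $a_i=0$, and the same formula holds with $\chi_i\xi$ in place of $\xi$. Thus $R_\gamma-R_S\geq K/2-C$ where $\chi_i=1$ and $r\leq r_0$, with $C$ independent of $K$. Elsewhere, $R_\gamma-R_S\geq-\epsilon$, with $\epsilon$ as small as we wish.

The Gauss and Riccati equations for the spheres $\{s=\mathrm{const}\}$ give
$$R_{g_i}=R_{g_0}+\varrho_0^{-2}(R_\gamma-R_S)+O(\lambda)+O(\xi).$$
The implied constants depend only on $i$, and the $O(\lambda)$ term occurs only for $s\in[1,i+1]$. So $R_{g_i}>0$ if $K$ is large and then $\epsilon$ and $\xi$ are small. The spheres have mean curvature
$$(n-1)\frac{\varrho_0'}{\varrho_0}-a_i'\lambda+O(\xi)\geq(n-2)\frac{\varrho_0'}{\varrho_0}+O(\xi)>0,$$
so there are no compact minimal hypersurfaces. Also, $g_i=g_0$ near infinity, so $\madm(g_i)=m_0$.

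Finally, $h\leq g_i\leq Ch$ uniformly in $i$. For $s\leq i$, the metrics $g_i$ and $h$ agree along the planes spanned by the chosen circles. Any two points are joined by a minimizing $h$-geodesic lying in a plane through the origin, and a small rotation takes that plane to a chosen one. Hence $d_{g_i}\to d_h$ locally uniformly. The balls about $0$ are the sets $\{s<\mathrm{const}\}$ for all of these metrics. Uniform convergence of uniformly bi-Lipschitz distances implies intrinsic flat convergence \cite[Appendix]{HLS}, which completes the proof. \qed

\section{The two-dimensional case}

The analog of Theorem \ref{thm_main} for surfaces, asked about in \cite{J2}, is elementary. Suppose complete asymptotically conical surfaces of nonnegative curvature and cone angles $2\pi\alpha_i$ converge to an asymptotically conical surface of cone angle $2\pi\alpha$, in the pointed $C^0$ or intrinsic flat volume sense. By the Bishop--Gromov inequality, every ball of radius $r$ in the $i$th surface has area at least $\pi\alpha_ir^2$. These bounds pass to the limit for arbitrarily large $r$, so $\alpha\geq\limsup\alpha_i$. That is, the mass $1-\alpha$ is lower semicontinuous.

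\section*{Appendix: smoothing, and large coordinate spheres}

The first lemma is a version of Gromov's smoothing of mean curvature bounds \cite{Gr}, which is also used in \cite{BZ}.

\begin{lemma}\label{lemma_smooth}
Let $K$ be a compact subset of a complete Riemannian manifold, let $d=\dist(\cdot,K)$, and let $\eta$ be a continuous function. Suppose that every $x\in\partial K$ touched by an exterior ball lies on the boundary of a smooth domain contained in $K$ whose mean curvature at $x$ is at most $\eta(x)$. Then there are smooth compact domains $D_j\subset\{d<1/j\}$, containing $K$ in their interiors, with mean curvature at most $\eta+1/j$. Near any point at which $K$ is a $C^1$ domain, the $\partial D_j$ are graphs converging to $\partial K$ in $C^1$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. Let $s>0$ be small and let $Q=\{s\leq d\leq4s\}$. Given $z\in Q$, take a nearest point $x\in K$, and bend the barrier at $x$ slightly inward. The distance from the bent hypersurface is smooth near $z$, is at least $d$, and equals $d$ at $z$. By the Riccati equation, its level set through $z$ has mean curvature less than $\eta(z)+\epsilon$ at $z$, provided $s$ is small.

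Add $\dist(\cdot,z)^4$ and extend. This gives a smooth function $f_z$ with $f_z(z)=d(z)$ and $f_z>d$ on $Q\setminus\{z\}$. On a small neighborhood $U_z$ of $z$, its gradient is close to the unit tangent of the geodesic from $x$, and its level sets have mean curvature less than $\eta+\epsilon$. Subtract from $f_z$ a constant in $(0,s)$ so small that $Q\cap\{f_z\leq d\}\subset U_z$. By compactness, finitely many of these functions, say $f_1,\dots,f_L$, satisfy $d-s<\min_kf_k<d$ on $Q$. Put
$$F_\lambda=-\frac1\lambda\log\sum_ke^{-\lambda f_k},\qquad\lambda\in\mathbb N.$$

By Sard's theorem, choose $t\in(s,2s)$ that is a regular value of every $F_\lambda$, and of the restriction of each $f_k$ to each hypersurface $\{f_k=f_{k'},\ \nabla f_k\neq\nabla f_{k'}\}$. Then $\nabla f_k$ and $\nabla f_{k'}$ never point in opposite directions where $f_k=f_{k'}=t$. For large $\lambda$, the set
$$D=\{d\leq s\}\cup\{z\in Q:F_\lambda(z)\leq t\}$$
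is a smooth compact domain. Let $w_k=e^{-\lambda f_k}/\sum_{k'}e^{-\lambda f_{k'}}$. On $\partial D$ we have $\nabla F_\lambda=\sum w_k\nabla f_k$ and
\begin{equation}\label{eqn_H}
|\nabla F_\lambda|\,H=\sum_kw_k\tr_{\partial D}\nabla^2f_k-\lambda\sum_kw_k\left|(\nabla f_k)^\top\right|^2.
\end{equation}

Suppose that $H\geq\eta+2\epsilon$ at points $z_\lambda\in\partial D$ for arbitrarily large $\lambda$. Pass to a subsequence along which the points, normals, and weights converge, say to $z$, $\nu$, and $\bar w_k$. If $\bar w_k>0$, then $f_k(z)=t<d(z)$, so $z$ lies in the neighborhood chosen for $f_k$. The last term in \eqref{eqn_H} must stay bounded, so these $\nabla f_k(z)$ are all parallel to $\nu$. By the choice of $t$, they point in the same direction, which must be that of $\nu$. Thus $|\nabla F_\lambda|\to\sum\bar w_k|\nabla f_k|>0$. Now \eqref{eqn_H} gives $\limsup H(z_\lambda)\leq\eta(z)+\epsilon$, a contradiction. Hence $H<\eta+2\epsilon$ for large $\lambda$. Letting $\epsilon,s\to0$ produces the $D_j$.

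Near a point where $K$ is a $C^1$ domain, every $\nabla f_k$ whose weight is not exponentially small is close to the outward normal of $K$. So the normals of $\partial D_j$ converge to that of $\partial K$. Each short transversal segment then crosses $\partial D_j$ exactly once, which proves the last statement.
\end{proof}

The second lemma is due to Miao and Fan--Shi--Tam for $n=3$ \cite{FST}; see \cite{GH} for all $n$. We include the computation.

\begin{lemma}\label{lemma_spheres}
If the end of $N$ is AF in the smooth sense, then $\madm(N)\leq\miso(N)$.
\end{lemma}

\begin{proof}
Write $h=\delta+k$ and $m=\madm(N)$. On the Euclidean spheres $S_r$, put $\alpha(r)=\frac12\int_{S_r}\tr_{S_r}k$ and $\gamma(r)=\frac12\int_{S_r}\tr k$. Since $2\tau>n-2$,
$$P(N_r)=\omega r^{n-1}+\alpha+o(r),\qquad\tfrac d{dr}|N_r|=\omega r^{n-1}+\gamma+o(r).$$
Up to a tangential divergence, the mass integrand is $-\partial_r\tr_{S_r}k+\frac{n-1}rk_{rr}-\frac1r\tr_{S_r}k$. Integrating it over $S_r$ gives $\gamma-\frac{(r\alpha)'}{n-1}=\omega mr+o(r)$. Therefore
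$$|N_r|-V_0(P(N_r))=\int^r\gamma-\frac{r\alpha}{n-1}+o(r^2)=\frac{\omega m}2r^2+o(r^2).\qedhere$$
\end{proof}

\end{document}
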